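# Chemotaxis models with signal-dependent sensitivity and a logistic source: birth, motion and merging of spikes at large sensitivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limit as $\chi_0\to\infty$ of the chemotaxis model

$$
\mathsf u_t=\Delta \mathsf u-\chi_0\nabla\cdot\Big(\frac{\mathsf u}{(1+\mathsf v)^\beta}\nabla \mathsf v\Big)+a\mathsf u-b\mathsf u^2,\qquad 0=\Delta \mathsf v-\mu \mathsf v+\nu \mathsf u \tag{CM}
$$

on a flat two-dimensional torus, or on a rectangle with Neumann conditions, for populations of total size $O(1/\chi_0)$. For every $\beta\ge0$, and without symmetry assumptions, $\nu\chi_0\mathsf u$ converges globally in time to a background density plus finitely many moving Dirac masses, each of weight exactly $8\pi$. The limit solves an explicit PDE–ODE system. New spikes appear when the background blows up, and colliding spikes merge into a single spike of weight $8\pi$. We prove that this evolution is unique through all such events, and that only finitely many occur in bounded time. We also identify the shape of the spikes and show that their time-averaged height is at least three times the carrying capacity. For $\beta=0$, the results describe the limit of vanishing logistic damping beyond the blow-up time of the Keller–Segel system.

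## 1. Introduction

We consider the system

$$
\begin{cases}
\mathsf u_t=\Delta \mathsf u-\chi_0\nabla\cdot\big(\mathsf u(1+\mathsf v)^{-\beta}\nabla \mathsf v\big)+a\mathsf u-b\mathsf u^2, & x\in\mathbb T,\\
0=\Delta \mathsf v-\mu \mathsf v+\nu \mathsf u, & x\in\mathbb T,
\end{cases}\tag{1.1}
$$

where $\mathbb T$ is a flat two-dimensional torus, $\chi_0,b,\mu,\nu>0$ and $a,\beta\ge0$. Even reflection turns the Neumann problem on a rectangle into a special case of (1.1). Here $\mathsf u$ is the density of a population that is attracted by its own signal $\mathsf v$, and $\beta$ measures the loss of sensitivity at high signal levels.

For large $\chi_0$, simulations of logistic chemotaxis models show narrow spikes that move and merge, while new spikes emerge in the gaps [11, 20]. The purpose of this paper is to find and justify the law governing this process in two dimensions.

A planar spike has height of order one and width of order $\chi_0^{-1/2}$. We therefore put

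$$
u=\nu\chi_0\mathsf u,\qquad v=\chi_0\mathsf v,\qquad \varepsilon=\frac{b}{\nu\chi_0},\qquad S(v)=\Big(1+\frac{\nu\varepsilon}{b}v\Big)^{-\beta},\tag{1.2}
$$

and obtain

$$
u_t=\Delta u-\nabla\cdot(uS(v)\nabla v)+au-\varepsilon u^2,\qquad v=G*u,\tag{1.3}
$$

where $G$ is the Green function of $\mu-\Delta$ on $\mathbb T$. Setting $\varepsilon=0$ gives the Keller–Segel system with linear growth, whose solutions can blow up in finite time [10, 18]. The problem is to find the limit of (1.3) after that time.

### 1.1. A brief review of related results

Chen, Ruau and Shen [3, 4, 5] studied (1.1) with general exponents. On an interval, they showed in [5] that $\beta$ controls both the threshold and the direction of the first bifurcation. They also proved that stationary solutions develop unbounded gradients as $\chi_0\to\infty$, provided that $\liminf\max\mathsf u>a/b$. They left open the existence and the limiting behavior of such solutions. The present work is motivated by these questions and by their time-dependent simulations.

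For $\beta=0$, Kong, Wei and Xu [13] constructed planar stationary multi-spike solutions. Spike motion in one dimension was analyzed by asymptotic methods in [12]. Winkler [26] and Lankeit [15] proved that the carrying capacity can be exceeded by an arbitrary amount at intermediate times.

Continuation past blow-up has been studied for regularizations that conserve mass. Velázquez derived a point dynamics by matched asymptotics [23] and proved local well-posedness of the resulting model [24]. Dolbeault and Schmeiser [8] obtained subsequential limits with a defect measure, and derived a point dynamics under the assumption that the limit consists of a smooth part and smoothly moving atoms. Luckhaus, Sugiyama and Velázquez [16] constructed measure-valued limits for two regularizations and showed that they differ. These works do not prove uniqueness of the limit through singular times, and they do not treat logistic damping. Note also that a single blow-up can involve several colliding concentrations [7].

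### 1.2. Statements of the main results and remarks

We call a finite nonnegative measure **admissible** if it has the form

$$
\sigma_0=\rho_0+\sum_{j=1}^kM_j\delta_{x_j},\qquad k\ge0,\quad M_j\ge8\pi,
$$

where the $x_j$ are distinct and $\rho_0$ has no atoms. Every nonnegative integrable function is admissible.

The limit of (1.3) will be $\sigma(t)=\rho(t)+8\pi\sum_j\delta_{\xi_j(t)}$, where

$$
\begin{cases}
\rho_t=\Delta\rho-\nabla\cdot(\rho\,\nabla G*\sigma)+a\rho-8\pi\sum_{j}\rho(t,\xi_j)\,\delta_{\xi_j},\\[2pt]
\dot\xi_j=(\nabla G*\rho)(t,\xi_j)+8\pi\sum_{i\ne j}\nabla G(\xi_j-\xi_i).
\end{cases}\tag{1.4}
$$

For $\kappa\in(0,1)$, let $[f]_\kappa$ be the Hölder seminorm and put

$$
\mathcal N_t(f)=t\|f\|_\infty+t^{1+\kappa/2}[f]_\kappa .\tag{1.5}
$$

**Definition 1.1.** A *spike solution on $(s_0,s_1)$ issued from $\sigma_0$* consists of a locally Hölder continuous function $\rho\ge0$ on $(s_0,s_1)\times\mathbb T$ and nonintersecting $C^1$ trajectories $\xi_1,\dots,\xi_k$ with the following properties. System (1.4) holds, its first equation in the sense of distributions. As $t\downarrow s_0$, we have $\rho(t)\rightharpoonup\rho_0$, $\xi_j(t)\to x_j$, and $\mathcal N_{t-s_0}(\rho(t))\to0$ for some $\kappa$.

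Thus the excess mass $M_j-8\pi$ disappears at once. Our first theorem says that (1.4) is globally well posed.

**Theorem 1.1 (The spike flow).** *Let $\sigma_0$ be admissible. There are unique times $0=t_0<t_1<\cdots$, which either end with $+\infty$ or tend to $+\infty$, and a unique family $\sigma(t)$, $t\notin\{t_n\}$, with the following properties.*

1. *On $(0,t_1)$, $\sigma$ is the unique maximal spike solution issued from $\sigma_0$.*
2. *If $0<t_n<\infty$, the weak limit $\sigma(t_n-)$ exists, is admissible, and has at least one atom. On $(t_n,t_{n+1})$, $\sigma$ is the unique maximal spike solution issued from it.*

*Moreover, let admissible measures $\sigma_0^i$ converge weakly to $\sigma_0$, and let $s_i\to t\notin\{t_n\}$ be times at which their flows $\sigma^i$ are defined. Then $\sigma^i(s_i)\rightharpoonup\sigma(t)$.*

Positive continuous data $u_0^\varepsilon$, indexed by a family or a sequence $\varepsilon\to0$, are called **well prepared** for $\sigma_0$ if

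$$
u_0^\varepsilon\rightharpoonup\sigma_0\qquad\text{and}\qquad\varepsilon\log(e+\|u_0^\varepsilon\|_\infty)\to0.\tag{1.6}
$$

The main example is $u_0^\varepsilon=u_0$, independent of $\varepsilon$. By mollification, every admissible measure has well-prepared data.

**Theorem 1.2 (The limit of large sensitivity).** *Let $\beta\ge0$, let $\sigma_0$ be admissible, and assume (1.6). For every $T>0$, the classical solution $u^\varepsilon$ of (1.3) exists on $[0,T]$ when $\varepsilon$ is small. On each interval $(t_n,t_{n+1})$, the following hold as $\varepsilon\to0$.*

1. *$u^\varepsilon(t)\rightharpoonup\sigma(t)$ locally uniformly in $t$, and $u^\varepsilon\to\rho$ locally uniformly away from the trajectories $\xi_j$.*
2. *In the sense of measures on $(t_n,t_{n+1})\times\mathbb T$,*
$$
\varepsilon(u^\varepsilon)^2\rightharpoonup8\pi\sum_j\big(a+\rho(t,\xi_j(t))\big)\,\delta_{\xi_j(t)}\,dt.\tag{1.7}
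$$

Theorems 1.1 and 1.2 are proved in Section 5.

**Remark 1.1.**

(1) The whole family converges, and no assumption is made about the blow-ups or the collisions. If $\beta=0$, the theorem also covers $b\to0$ with $\chi_0$ and the initial data fixed.

(2) The exponent $\beta$, which governs the onset of patterns in [5], is absent from the limit.

(3) In contrast to [8, 23], the atoms do not grow. By (1.7), the damping removes exactly what a spike gains by reproduction and by absorption of the background.

(4) Merging destroys mass. For example, if $\rho=0$ and there are just two nearby spikes, then $\frac{d}{dt}|\xi_1-\xi_2|^2$ is close to $-16$. They collide in finite time, and half of the population is lost at that instant.

(5) On a rectangle, a spike has weight $8\pi$ in the interior, $4\pi$ on a side, and $2\pi$ at a corner. Arrival at the boundary is a collision with mirror images, and is covered by the theorems.

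The next theorem, proved in Section 6, describes the inside of a spike. Put $Q(y)=(1+|y|^2/8)^{-2}$.

**Theorem 1.3 (Shape and height of the spikes).** *In Theorem 1.2, fix $[t',t'']\subset(t_n,t_{n+1})$ and a spike $\xi_j$. Let $h^\varepsilon(t)$ be the maximum of $u^\varepsilon(t)$ on a small fixed-radius closed disc about $\xi_j(t)$, attained at $y^\varepsilon(t)$. Then*

$$
\varepsilon\int_{t'}^{t''}h^\varepsilon\,dt\longrightarrow3\int_{t'}^{t''}\big(a+\rho(t,\xi_j(t))\big)\,dt.\tag{1.8}
$$

*Moreover, there are sets $Z^\varepsilon\subset[t',t'']$ with $\varepsilon\int_{Z^\varepsilon}h^\varepsilon\,dt\to0$ such that*

$$
\frac1{h^\varepsilon(t)}\,u^\varepsilon\Big(t,\,y^\varepsilon(t)+\frac{y}{\sqrt{h^\varepsilon(t)}}\Big)\longrightarrow Q(y),
$$

*locally uniformly in $y$ and uniformly in $t\in[t',t'']\setminus Z^\varepsilon$.*

The peak value of $\mathsf u$ is $\varepsilon h^\varepsilon/b$. Hence, after the first spike is born, the time-averaged peak is asymptotically at least $3a/b$ on every time interval. For stationary solutions we obtain the following planar counterpart of [5, Theorem 1.4], in which the lower bound on the maximum is a conclusion.

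**Theorem 1.4 (Stationary spikes).** *Let $a>0$, and let $\mathsf u_n$ be positive stationary solutions of (1.1) with $\chi_0=\chi_n\to\infty$ and $\sup_n\chi_n\int\mathsf u_n<\infty$. Along a subsequence, $\nu\chi_n\mathsf u_n\rightharpoonup\rho+8\pi\sum_{j=1}^k\delta_{x_j}$, where $k\ge1$ and $(\rho,x_1,\dots,x_k)$ is a stationary solution of (1.4). For each $j$ there are points $y_n\to x_j$ such that, locally uniformly in $y$,*

$$
\mathsf u_n\Big(y_n+\frac{y}{\sqrt{\nu\chi_nH_j}}\Big)\longrightarrow H_jQ(y),\qquad H_j=\frac{3(a+\rho(x_j))}{b}\ge\frac{3a}b .
$$

**Remark 1.2.** We do not treat curved boundaries, the other exponents allowed in [5], populations much larger than $1/\chi_0$, or the one-dimensional problem.

The main difficulty is that the spikes have exactly the critical mass, so that any loss would let them dissolve. Two ideas deal with this. First, we show that $\log\|u\|_\infty=o(1/\varepsilon)$, which prevents the damping from pushing a spike below $8\pi$. Second, we define the background at positive $\varepsilon$ by solving the equation in nondivergence form, with $v$ frozen and the spikes removed from the data. The remainder then satisfies a closed second-moment inequality.

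The paper is organized as follows. Section 2 contains linear estimates, and Section 3 contains the bounds for (1.3). In Section 4 we prove uniqueness for (1.4). Theorems 1.1 and 1.2 are proved in Section 5, and Theorems 1.3 and 1.4 in Section 6.

## 2. Preliminary estimates

### 2.1. Notation and basic inequalities

Fix $r_0\le1$ such that discs of radius $10r_0$ are embedded in $\mathbb T$. Write $Q_r(t,x)=(t-r^2,t]\times B_r(x)$. A classical solution of (1.3) exists as long as it stays bounded; see [3, Proposition 1.1] for the standard argument. Integrating (1.3), we find for $t\le T$

$$
\int u(t)+\varepsilon\int_0^t\|u\|_2^2\le e^{aT}\int u(0)\le M,\tag{2.1}
$$

where $M\ge1$ is fixed. Constants $c,C$ may depend on $M$, $T$ and the fixed parameters, but not on $\varepsilon$. We use that

$$
0<S\le1,\qquad 0\le-S'\le C\varepsilon,\qquad 1-S(v)\le C\varepsilon v.
$$

Near $0$, $G$ is the sum of $\frac1{2\pi}K_0(\sqrt\mu|x|)$ and a smooth even function. With $\mathsf K(x)=-x/(2\pi|x|^2)$, this gives

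$$
0<G\le C\log\Big(e+\frac1{|x|}\Big),\quad|\nabla^iG|\le\frac C{|x|^{i}}\ \ (i=1,2),\quad\nabla G=\mathsf K+O\Big(|x|\log\frac1{|x|}\Big)\ \text{ as }x\to0.\tag{2.2}
$$

Let $f\ge0$ and $\int f\le M$. Splitting each convolution at a suitable radius gives

$$
\big\||\nabla G|*f\big\|_\infty\le C\|f\|_\infty^{1/2},\qquad\|G*f\|_\infty+\big\||\nabla G|*|\nabla G|*f\big\|_\infty\le C\log(e+\|f\|_\infty).\tag{2.3}
$$

If also $t\le r_0^2$ and $\mathcal N_t(f)\le1$, then

$$
t^{1/2}\|\nabla G*f\|_\infty+t\|\nabla^2G*f\|_\infty\le C\mathcal N_t(f)^{1/2}.\tag{2.4}
$$

For the second derivatives, subtract $f(x)$ and use the Hölder bound on $B_{\sqrt t}(x)$, which leaves a boundary term $O(\|f\|_\infty)$. Outside this disc, use the Cauchy–Schwarz inequality.

The Hardy–Littlewood–Sobolev inequality and interpolation give $\|\nabla v\|_4\le C\|u\|_{4/3}\le C\|u\|_2^{1/2}$. Also $\|v\|_\infty\le C\|u\|_{8/7}$. Thus

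$$
\|v\|_\infty\le C\|u\|_2^{1/4},\qquad\int u|\nabla v|\le C\|u\|_2,\qquad\int u|\nabla v|^2\le C\|u\|_2^2.\tag{2.5}
$$

Hence $\mathsf e(t):=\int(1-S)u|\nabla v|\le C\varepsilon\|u\|_2^{5/4}$. By (2.1) and Hölder's inequality,

$$
\int_0^Tt^{-1/4}\,\mathsf e(t)\,dt\le C\varepsilon^{3/8}.\tag{2.6}
$$

We use the symmetrization of Senba and Suzuki [21]:

$$
\int f\,\nabla\phi\cdot\nabla G*f=\frac12\iint H_\phi(x,y)f(x)f(y),\qquad H_\phi=(\nabla\phi(x)-\nabla\phi(y))\cdot\nabla G(x-y).\tag{2.7}
$$

Since $|H_\phi|\le C\|\nabla^2\phi\|_\infty$, we obtain for $\phi\ge0$ and $s<t$

$$
\int\phi u(t)\le\int\phi u(s)+C\|\phi\|_{C^2}\,(t-s+\varepsilon^{3/8}).\tag{2.8}
$$

For a vector field $\mathbf b$, put $\mathcal L=\partial_t-\Delta+\mathbf b\cdot\nabla$. With $\mathbf b=S(v)\nabla v$, equation (1.3) reads

$$
\mathcal Lu=u\big((S-\varepsilon)u+a-\mu Sv+|S'||\nabla v|^2\big),\tag{2.9}
$$

and on all discs $B_r$,

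$$
\operatorname{div}\mathbf b=S(\mu v-u)-|S'||\nabla v|^2\le\mu v,\qquad r^{-1/3}\|\mathbf b\|_{L^{3/2}(B_r)}+\|v\|_{3/2}\le C.\tag{2.10}
$$

### 2.2. Linear estimates for attracting drifts

The estimates in this subsection follow the methods of Nash and Moser [17]. The use of a one-sided bound on $\operatorname{div}\mathbf b$ for drifts of critical size is taken from Nazarov and Ural'tseva [19]. We include proofs of the versions we need. All solutions here are classical.

On a cylinder $(-1,0]\times B$, consider the hypothesis

$$
V,W\ge0,\qquad\operatorname{div}\mathbf b\le V+W,\qquad\sup_t\big\||\mathbf b|+V\big\|_{L^{3/2}(B)}\le K.\tag{H}
$$

By (2.10), $S\nabla v$ satisfies (H) with $V=\mu v$ and $W=0$, uniformly under parabolic rescaling to small scales.

**Lemma 2.1.** *Assume (H) on $Q_1=Q_1(0,0)$. If $Z\ge0$ and $\mathcal LZ\le(V-W)Z$, then $Z(0,0)\le C(K)\|Z\|_{L^2(Q_1)}$.*

*Proof.* Let $p\ge2$ and $g=Z^{p/2}$. Let $0\le\zeta\le1$ vanish near the parabolic boundary, and put $N=p+\|\zeta\|_{C^1}$. Multiply by $p\zeta^4Z^{p-1}$ and integrate the drift term by parts. The terms containing $W$ add up to $(1-p)\int W\zeta^4g^2\le0$. Hence

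$$
\frac d{dt}\|\zeta^2g\|_2^2+\frac12\|\nabla(\zeta^2g)\|_2^2\le CN^2\int_{\{\zeta>0\}}g^2+CN\int(|\mathbf b|+V)\zeta^3g^2 .
$$

The last integral is at most $K\|\zeta^2g\|_{18}^{3/2}\|g\|_{L^2(\{\zeta>0\})}^{1/2}$. By the Sobolev and Young inequalities, it can be absorbed at the cost of replacing $N^2$ by $N^4$. Ladyzhenskaya's inequality then gives

$$
\iint(\zeta^2g)^4\le C\Big(N^4\iint_{\{\zeta>0\}}g^2\Big)^2 .
$$

Iterating with $p=2^n$ on cylinders that shrink to $Q_{1/2}$ proves the claim. $\square$

**Lemma 2.2.** *Let $L\ge1$, and assume (H) with $W=0$ on $(-1,0]\times B_{2L}$. Suppose that $U>0$, $\mathcal LU\ge-VU$, and*

$$
\big|\{U\ge1\}\cap\big((-1,-\tfrac12)\times B_L\big)\big|\ge\theta>0 .
$$

*Then $U\ge c(K,L,\theta)>0$ on $[-\frac14,0]\times B_L$.*

*Proof.* The function $z=\log(1+1/U)\ge0$ satisfies $\mathcal Lz+|\nabla z|^2\le V$. Put

$$
\zeta=\Big(1-\frac{|x|^2}{4L^2}\Big)_+,\qquad\omega=\frac{\zeta^4}{\int\zeta^4},\qquad\bar z=\int\omega z,\qquad D^2=\int\omega|\nabla z|^2 .
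$$

The weighted Poincaré inequality [17] states that $\int\omega|z-\bar z|^2\le CD^2$. With the Sobolev inequality, it gives $\|\zeta^3z\|_3\le C(D+\bar z)$. Therefore

$$
\bar z'+D^2\le-\int\nabla\omega\cdot\nabla z+\int z(\mathbf b\cdot\nabla\omega+V\omega)+\int V\omega\le C(1+D+\bar z),
$$

and so $\bar z'+\frac12D^2\le C(1+\bar z)$.

Let $\mathcal S$ be the set of $t\in(-1,-\frac12)$ at which $|\{U\ge1\}\cap B_L|\ge\theta$. Then $|\mathcal S|\ge\theta/(2|B_L|)$. Since $z\le1$ where $U\ge1$, the Poincaré inequality gives $(1+\bar z)^2\le C(1+D^2)$ on $\mathcal S$. For large $C'$, the function $y=e^{-C't}(1+\bar z)$ thus satisfies $y'\le-cy^2\mathbf 1_{\mathcal S}$.

It follows that $\bar z\le C$ on $[-\frac12,0]$, and then that $\int_{-1/2}^0D^2\le C$. So $z$ is bounded in $L^2((-\frac12,0)\times B_{3L/2})$. Lemma 2.1, applied to $1+z$ on cylinders of radius $\frac12$, bounds $z$ on $[-\frac14,0]\times B_L$. $\square$

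**Lemma 2.3.** *There is $\kappa=\kappa(M)\in(0,1)$ with the following property. Let $\mathbf b=S\nabla v$ and $t\le r_0^2$. Suppose that $|Z|\le A$ and $|\mathcal LZ|\le CA(t^{-1}+v)$ on $[t/2,t]\times\mathbb T$. Then the parabolic $\kappa$-Hölder seminorm of $Z$ on $[3t/4,t]\times\mathbb T$ is at most $C'At^{-\kappa/2}$.*

*Proof.* Fix $(t_*,x_*)$ in the latter set. For $r\le\sqrt t/2$, let $O(r)$ be the oscillation of $Z$ on $(t_*-r^2,t_*]\times B_{2r}(x_*)$. On this cylinder,

$$
r^{2/3}\|\mathcal LZ\|_{L^{3/2}(B_{2r})}\le F:=CA(r/\sqrt t)^{2/3}.
$$

If $O(r)>0$, one of the functions $2(Z-\inf Z+F)/O(r)$ and $2(\sup Z-Z+F)/O(r)$ is at least $1$ on half of $(t_*-r^2,t_*-r^2/2)\times B_r(x_*)$. After rescaling, Lemma 2.2 applies to it with $L=1$ and $V=\mu v+|\mathcal LZ|/F$. This gives $O(r/2)\le(1-c)O(r)+F$, and iteration proves the lemma. $\square$

## 3. Regularity below the critical mass and a subexponential bound

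### 3.1. Regularity below $8\pi$

**Lemma 3.1.** *Let $u_n$ solve (1.3) with $\varepsilon_n\to0$ and mass at most $M$. Let $\lambda_n\to0$ and $0<T_*\le\infty$, and put*

$$
U_n(t,y)=\lambda_n^2u_n(s_n+\lambda_n^2t,\;y_n+\lambda_ny).
$$

*Suppose there is $A$ such that $U_n\le A$ on each compact subset of $(-T_*,0]\times\mathbb R^2$ for large $n$. Then, along a subsequence, $U_n\to U$ and the rescaled fields $\lambda_n\nabla v_n$ converge to $\mathsf K*U$, both locally uniformly. For some measurable $\vartheta(t)\in[0,1]$, the limit is a weak solution of*

$$
U_t=\Delta U-\vartheta(t)\,\nabla\cdot(U\,\mathsf K*U).\tag{3.1}
$$

*Proof.* By (2.2), on $B_{R/2}$ the rescaled field equals $\mathsf K*(U_n\mathbf 1_{B_R})+O(R^{-1}+\lambda_n)$. It is therefore locally bounded. Interior Hölder estimates for equations in divergence form [14] give compactness of $U_n$. The formula above then gives convergence of the fields. The rescaled $S(v_n)$ has gradient $O(\varepsilon_n)$, so we may take for $\vartheta$ a weak-$*$ limit of its values at $y=0$. $\square$

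Estimates of the following type go back to [21]. Our proof uses Wei's monotonicity formula [25] and the three-point inequality in the form of Fournier and Tardy [9].

**Lemma 3.2.** *For $\delta>0$ there are $C_\delta,\varepsilon_\delta>0$ such that the following holds for $\varepsilon\le\varepsilon_\delta$ and $r\le r_0$. If $\int_{B_r(x_*)}u(t)\le8\pi-\delta$ for all $t\in[t_*-r^2,t_*]$, then $u(t_*,x_*)\le C_\delta r^{-2}$.*

*Proof.* Otherwise there are $\varepsilon_n\to0$ and cylinders $Q_{r_n}(t_n^*,x_n^*)$ satisfying the hypothesis, with $r_n^2u_n(t_n^*,x_n^*)\to\infty$. Put $d=\max\{|x-x_n^*|,\sqrt{t_n^*-t}\}$, and let $(s_n,y_n)$ maximize $(r_n-d)^2u_n$ on the closed cylinder. Write $d_n=r_n-d(s_n,y_n)$ and $\lambda_n^{-2}=u_n(s_n,y_n)$. Then $d_n/\lambda_n\to\infty$, and $u_n\le4\lambda_n^{-2}$ on $Q_{d_n/2}(s_n,y_n)$. Lemma 3.1 yields a bounded solution of (3.1) on $(-\infty,0]\times\mathbb R^2$ with $U(0,0)=1$ and mass at most $m=8\pi-\delta$.

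Put $s=1-t$, $\theta=1-m/8\pi>0$, and

$$
\phi(t,X)=s^{-\theta}e^{-|X|^2/8s},\qquad f=\frac{\phi}{4s},\qquad P(t)=\iint\phi(t,x-y)U(x)U(y).
$$

Since $\nabla\phi=-fX$,

$$
P'=\iint(\phi_t+2\Delta\phi)\,UU+\frac{\vartheta}{\pi}\,\Gamma,\qquad\Gamma=\iiint f(x-y)\frac{(x-y)\cdot(x-z)}{|x-z|^2}\,UUU .
$$

The test function is allowed because $U$ has finite mass and $\mathsf K*U$ is bounded.

If $X+Y+Z=0$, then

$$
\big(f(X)X+f(Y)Y+f(Z)Z\big)\cdot\Big(\frac X{|X|^2}+\frac Y{|Y|^2}+\frac Z{|Z|^2}\Big)\ge0 .
$$

Indeed, assume $|X|\le|Y|\le|Z|$ and eliminate $Y$. Both factors become nonnegative combinations of $X$ and $-Z$, and $X\cdot Z\le0$. Integrating with $(X,Y,Z)=(x-y,y-z,z-x)$ gives $6\Gamma\le3m\iint fUU$.

Since $\phi_t+2\Delta\phi=(\theta-1)\phi/s=-mf/2\pi$, we conclude that $P'\le0$. Thus $P(0)\le m^2(1-t)^{-\theta}\to0$ as $t\to-\infty$, which contradicts $U(0,0)=1$. $\square$

### 3.2. A subexponential bound

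The next proposition is a quantitative analogue of the absence of type I blow-up in the planar Keller–Segel system; see [22]. At each scale, a collapse either uses up a large amount of $\iint u^2$ or leaves a definite amount of mass behind. Both are limited by (2.1).

**Proposition 3.1.** *For every $\eta>0$ there is $C_\eta$ such that the following holds for small $\varepsilon$. If $t_*\le T$ and $S(v)\ge\varepsilon$ on $[0,t_*]\times\mathbb T$, then*

$$
\log\big(t_*\|u(t_*)\|_\infty\big)\le\frac\eta\varepsilon+C_\eta .
$$

*Proof.* Let $A=u(t_*,x_*)=\|u(t_*)\|_\infty$ and $\lambda_n=2^{-n}$. All discs below are centered at $x_*$. For $\lambda_n^2\le t_*$, put

$$
y_n^2=\int_{t_*-\lambda_n^2}^{t_*-\lambda_{n+1}^2}\|u\|_2^2\,dt,\qquad z_n=\sum_{i\ge0}2^{-i}y_{n+i}.
$$

By (2.1) and the Young and Cauchy–Schwarz inequalities,

$$
\sum_nz_n^2\le\frac{4M}\varepsilon,\qquad\int_{t_*-\lambda_n^2}^{t_*}\|u\|_2\,dt\le\lambda_nz_n .
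$$

Fix $K\ge1$, and let $L\ge2$ be a large multiple of $K$. Let $C_*$ be the constant of Lemma 3.2 for $8\pi-\delta=2$. Consider the indices $n$ with

$$
4C_*/A<\lambda_n^2\le\min\{t_*,\,r_0^2/L^2\}.
$$

There are at least $\log_4(At_*)-C(K)$ of them. Call such an index *good* if $z_n\le K$. At most $4M/(K^2\varepsilon)$ indices are not good.

Let $n$ be good. We claim that

$$
\int_{B_{L\lambda_n}}u(t)\ge1\qquad\text{for }t_*-\lambda_n^2\le t\le t_*-\lambda_n^2/2 .
$$

Suppose this fails at time $t$. Take a cutoff $\phi$ supported in $B_{L\lambda_n}$ and equal to one on $B_{L\lambda_n/2}$. By (2.5),

$$
\frac d{dt}\int\phi u\le C(L\lambda_n)^{-2}+C(L\lambda_n)^{-1}\|u\|_2 .
$$

Hence $\int_{B_{\lambda_n}}u\le1+CK/L\le2$ on $[t,t_*]$. Lemma 3.2 gives $A\le4C_*\lambda_n^{-2}$, a contradiction.

The function $U(t,y)=\lambda_n^2u(t_*+\lambda_n^2t,x_*+\lambda_ny)$ thus satisfies $\iint U\ge\frac12$ and $\iint U^2\le K^2$ on $(-1,-\frac12)\times B_L$. By the Cauchy–Schwarz inequality, $U\ge1/(2|B_L|)$ on a subset of measure at least $1/(16K^2)$. Since $S\ge\varepsilon$, (2.9) gives $\mathcal Lu\ge-\mu vu$. Lemma 2.2 now shows that $u(t_*)\ge c(K)\lambda_n^{-2}$ on $B_{\lambda_n}$.

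So each good index contributes mass at least $c(K)$ to the annulus $B_{\lambda_n}\setminus B_{\lambda_{n+1}}$ at time $t_*$. These annuli are disjoint. Therefore

$$
\log_4(At_*)\le C(K)+\frac M{c(K)}+\frac{4M}{K^2\varepsilon},
$$

and it remains to take $K$ large. $\square$

**Corollary 3.1.** *For well-prepared data and small $\varepsilon$, the solution exists on $[0,T]$, and*

$$
\Lambda:=\log\Big(e+\sup_{[0,T]\times\mathbb T}u\Big)=o(1/\varepsilon),\qquad v\le C\Lambda,\qquad\|1-S\|_\infty\le C\varepsilon\Lambda\to0.\tag{3.2}
$$

*Proof.* By (2.9), (2.3) and the maximum principle, $h=e+\|u\|_\infty$ satisfies $h'\le Ch^2$. So $h\le2h(0)$ up to time $c/h(0)$. As long as $\varepsilon\log h\le1$, (2.3) gives $\varepsilon v\le C$, and hence $S\ge c\ge\varepsilon$. Proposition 3.1 and (1.6) then improve the bound to $\varepsilon\log h=o(1)$. A continuity argument completes the proof. $\square$

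## 4. Uniqueness of spike solutions

**Proposition 4.1.** *Two spike solutions issued from the same admissible measure agree on their common interval of existence.*

*Proof.* We use scale-invariant time-weighted norms, as is customary for measure data [1, 2]. The field of a critical atom cannot be treated as a perturbation, so we include it in a dual equation.

Let $(\rho,\xi)$ and $(\tilde\rho,\tilde\xi)$ be the solutions, starting at time $0$, with a common exponent $\kappa$. It suffices to prove that they agree on some interval $(0,\tau]$, since the argument can be restarted at any later time. In this proof, $o(1)$ refers to $\tau\to0$.

Put $E=\nabla G*\rho$ and $\tilde E=\nabla G*\tilde\rho$. By (2.4), we can fix $\ell\le r_0$ and take $\tau\le\ell^2$ so small that on $(0,\tau]$

$$
|\xi_i-\xi_j|,\ |\tilde\xi_i-\tilde\xi_j|\ge4\ell\quad(i\ne j),\qquad|\dot\xi_j(s)|,\ |\dot{\tilde\xi}_j(s)|\le s^{-1/2}.
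$$

Choose exponents $q$ and $p$ with

$$
1<q<\min\Big\{\frac85,\frac2{2-\kappa}\Big\},\qquad p>2,\qquad\frac1q-\frac1p<\frac12 .
$$

Set $f=\rho-\tilde\rho$ and $d=\max_j|\xi_j-\tilde\xi_j|$. The quantities

$$
X=\sup_{s\le\tau}\big(s^{1-1/q}\|f\|_q+s^{1-1/p}\|f\|_p\big),\qquad Y=\sup_{s\le\tau}s^{-1/2}d
$$

are finite. Splitting $\nabla G$ at radius $\sqrt s$ gives $\|E-\tilde E\|_\infty\le CXs^{-1/2}$. The equations for the trajectories and (2.4) give $Y\le CX+o(1)Y$. Hence $Y\le CX$, and it remains to prove $X\le o(1)X$.

**Step 1.** We estimate the solutions of a dual problem.

Let $\zeta$ be a cutoff supported in $B_{2\ell}$ and equal to one on $B_\ell$. For small $h>0$, put

$$
R_j=\sqrt{|x-\xi_j(s)|^2+h^2},\qquad\mathbf B_h=-\sum_j\zeta(x-\xi_j)\frac{4(x-\xi_j)}{R_j^2},\qquad W_h=\sum_j\zeta(x-\xi_j)\frac{8h^2}{R_j^4}.
$$

Then $|\operatorname{div}\mathbf B_h+W_h|\le C$. For $t\le\tau$ and smooth $\psi$, solve

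$$
\varphi_s+\Delta\varphi+\mathbf B_h\cdot\nabla\varphi-W_h\varphi=0\quad(0<s<t),\qquad\varphi(t)=\psi .\tag{4.1}
$$

All constants below are independent of $h$. The maximum principle and integration give $\|\varphi\|_\infty\le\|\psi\|_\infty$ and $\|\varphi\|_1\le C\|\psi\|_1$. For $\psi\ge0$, Lemma 2.1 applies in reversed time with $\mathbf b=-\mathbf B_h$, $W=W_h$ and $V=C$. It shows that $A=\sup_s(t-s)\|\varphi(s)\|_\infty$ satisfies $A\le C(A\|\psi\|_1)^{1/2}$. By interpolation,

$$
\|\varphi(s)\|_{n_2}\le C(t-s)^{1/n_2-1/n_1}\|\psi\|_{n_1},\qquad1\le n_1\le n_2\le\infty .\tag{4.2}
$$

In the region $R_j<\sqrt{t-s}$, a direct computation gives

$$
(\Delta+\mathbf B_h\cdot\nabla-W_h)R_j=-\frac{3|x-\xi_j|^2+6h^2}{R_j^3}\le-\frac3{R_j}.
$$

In the same region,

$$
-\frac1{8s}+\frac1{2(t-s)}+\frac1{\sqrt s\,R_j}-\frac3{R_j^2}\le0 .
$$

Hence $(t/s)^{1/8}(t-s)^{-1/2}R_j$ is a supersolution of (4.1) there. It is at least one elsewhere, and the region is empty for $s$ close to $t$. By comparison,

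$$
|\varphi(s,x)|\le(t/s)^{1/8}(t-s)^{-1/2}R_j\,\|\psi\|_\infty .\tag{4.3}
$$

Given $(s,x)$, let $R=\min\{\sqrt{t-s},R_1,\dots,R_k\}$. On the cylinder $\mathcal Q=[s,s+R^2/64]\times B_{R/4}(x)$, each $R_j$ differs from its value at $(s,x)$ by at most $R/2$. Thus $R|\mathbf B_h|+R^2W_h\le C$ on $\mathcal Q$, and interior estimates [14] give

$$
|\nabla\varphi(s,x)|\le\frac CR\Big(\frac1{|\mathcal Q|}\iint_{\mathcal Q}|\varphi|^{q'}\Big)^{1/q'}.\tag{4.4}
$$

Together with (4.3), this yields

$$
\|\nabla\varphi(s)\|_\infty\le C(t/s)^{1/8}(t-s)^{-1/2}\|\psi\|_\infty .\tag{4.5}
$$

The set where $R<\sqrt{t-s}$ has area at most $C(t-s)$. On it, use (4.5) with terminal time $(s+t)/2$, followed by (4.2). On its complement, integrate the $q'$-th power of (4.4) in $x$ and use (4.2). For $n\in\{q,p\}$, we obtain

$$
\|\varphi(s)\|_{W^{1,q'}}\le C(t/s)^{1/8}(t-s)^{-\frac12-\frac1q+\frac1n}\|\psi\|_{n'}.\tag{4.6}
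$$

**Step 2.** We test the difference of the two equations with $\varphi$.

Put $D_j=G(\cdot-\xi_j)-G(\cdot-\tilde\xi_j)$ and $c_j=\tilde\rho(s,\tilde\xi_j)$. As $h\to0$, the field $8\pi\sum_j\nabla G(\cdot-\xi_j)-\mathbf B_h$ converges in $L^1$ to a bounded field $\mathbf R$. By (4.3), $\varphi(s,\xi_j)$ and $\int W_h|\varphi|$ tend to zero. The remaining point terms are $8\pi c_j\varphi(s,\tilde\xi_j)$, which we rewrite using

$$
\varphi(\xi_j)-\varphi(\tilde\xi_j)=\int(\nabla D_j\cdot\nabla\varphi+\mu D_j\varphi).
$$

Fix $s_0\in(0,t)$. By (4.5) and dominated convergence, up to an error that vanishes as $h\to0$,

$$
\int f(t)\psi=\int f(s_0)\varphi(s_0)+\int_{s_0}^t\!\!\int(\mathbf g\cdot\nabla\varphi+g_0\varphi),\tag{4.7}
$$

where

$$
\mathbf g=f(E+\mathbf R)+\tilde\rho(E-\tilde E)+8\pi\sum_j(\tilde\rho-c_j)\nabla D_j,\qquad g_0=af-8\pi\mu\sum_jc_jD_j .
$$

The first term on the right of (4.7) tends to zero as $s_0\to0$, uniformly in $h$. Indeed, $\varphi(s_0)$ is bounded, and by (4.4) it is equicontinuous away from the points $x_j$. Both $\rho(s_0)$ and $\tilde\rho(s_0)$ converge to $\rho_0$, which has no atoms.

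By (2.2), $\|D_j\|_q\le Cd$ and $|\nabla D_j|\le Cd\,|x-\xi_j|^{-1}|x-\tilde\xi_j|^{-1}$. Note that $d\le4\sqrt s$. On $B_{8\sqrt s}(\xi_j)$, use the Hölder bound on $\tilde\rho$ and $q(2-\kappa)<2$. Outside this disc, use the supremum bound and $q>1$. This gives

$$
\|(\tilde\rho-c_j)\nabla D_j\|_q\le C\mathcal N_s(\tilde\rho)\,d\,s^{1/q-2}.
$$

We also have $\|E+\mathbf R\|_\infty=o(1)s^{-1/2}$, $\|\tilde\rho\|_q=o(1)s^{1/q-1}$ and $\|g_0\|_q\le CXs^{-1/2}$. Since $d\le CX\sqrt s$,

$$
\|\mathbf g\|_q+\|g_0\|_q\le o(1)\,Xs^{1/q-3/2}.
$$

Insert this and (4.6) in (4.7). Let $h\to0$ and then $s_0\to0$. For $n\in\{q,p\}$, duality gives

$$
\|f(t)\|_n\le o(1)X\int_0^t(t/s)^{1/8}(t-s)^{-\frac12-\frac1q+\frac1n}s^{\frac1q-\frac32}\,ds\le o(1)X\,t^{\frac1n-1}.
$$

The integral converges by the choice of $q$ and $p$. Hence $X\le o(1)X$, so $X=Y=0$ for small $\tau$. $\square$

## 5. Convergence to the spike flow and proofs of Theorems 1.1 and 1.2

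### 5.1. Convergence on a short time interval

For an admissible measure, put $\omega(r)=\sup_x\rho_0(\overline B_{2r}(x))$. Since $\rho_0$ has no atoms, $\omega(r)\to0$ as $r\to0$.

**Proposition 5.1.** *There is $\eta_0=\eta_0(M)\in(0,1)$ with the following property. Let $\sigma_0$ be admissible, with $e^{a}\sigma_0(\mathbb T)<M$. Choose $\ell,R\in(0,r_0]$ such that*

$$
|x_i-x_j|\ge8\ell\quad(i\ne j),\qquad\omega(R)\le\eta_0 .
$$

*Then there are $\tau=\tau(M,\ell,R)>0$ and a spike solution on $(0,\tau)$ issued from $\sigma_0$. For all well-prepared data, conclusions (1) and (2) of Theorem 1.2 hold on $(0,\tau)$.*

*Proof.* We take $T=1$ and decrease $\tau\le r_0^2$ finitely many times. In this proof, $o(1)$ refers to $\varepsilon\to0$. We divide the proof into six steps.

**Step 1.** We split $u$ into a background and a remainder.

Using cutoffs on discs $B_{r_\varepsilon}(x_j)$, where $r_\varepsilon\to0$ slowly, write $u_0^\varepsilon=\rho_0^\varepsilon+w_0$. Here both terms are continuous and nonnegative, $w_0$ is supported in these discs, and

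$$
\rho_0^\varepsilon\rightharpoonup\rho_0,\qquad w_0\rightharpoonup\sum_jM_j\delta_{x_j}.
$$

By (2.3), there is $A$ such that $2|\nabla G*f|^2\le A\|f\|_\infty$ whenever $f\ge0$ and $\int f\le M$. Put

$$
g_1=|S'|\min\{|\nabla v|^2,A/t\},\qquad g_2=|S'||\nabla v|^2-g_1 .
$$

Keeping $v=G*u$ and $\mathbf b=S\nabla v$, define $\rho^\varepsilon$ by

$$
\mathcal L\rho^\varepsilon=\rho^\varepsilon\big((S-\varepsilon)\rho^\varepsilon+a-\mu Sv+g_1\big),\qquad\rho^\varepsilon(0)=\rho_0^\varepsilon .\tag{5.1}
$$

By (2.9), $u$ is a supersolution of this scalar equation. So $\rho^\varepsilon$ exists on $[0,1]$ and $0\le\rho^\varepsilon\le u$. Put

$$
w=u-\rho^\varepsilon\ge0,\qquad E=\nabla G*\rho^\varepsilon,\qquad\mathcal T=\rho^\varepsilon(Sw+g_2)\ge0 .
$$

By (2.10), $\mathcal T$ is the rate at which mass passes from $\rho^\varepsilon$ to $w$:

$$
\begin{aligned}
\rho^\varepsilon_t&=\Delta\rho^\varepsilon-\nabla\cdot(\rho^\varepsilon\mathbf b)+a\rho^\varepsilon-\varepsilon(\rho^\varepsilon)^2-\mathcal T,\\
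w_t&=\Delta w-\nabla\cdot(w\mathbf b)+aw-\varepsilon(u+\rho^\varepsilon)w+\mathcal T .
\end{aligned}\tag{5.2}
$$

**Step 2.** We estimate the background.

Suppose that $s\|\rho^\varepsilon(s)\|_\infty\le1$ on $[0,t]$. For each fixed $\varepsilon$, this is true for small $t$. By (2.3),

$$
\int\rho^\varepsilon|\mathbf b|\le\int u\,(|\nabla G|*\rho^\varepsilon)\le Cs^{-1/2}.
$$

Hence, for $\phi\in C^2(\mathbb T)$,

$$
\int\phi\rho^\varepsilon(t)+\int_0^t\!\!\int\phi\big(\mathcal T+\varepsilon(\rho^\varepsilon)^2\big)=\int\phi\rho_0^\varepsilon+O(\|\phi\|_{C^2}\sqrt t).\tag{5.3}
$$

For fixed $r\le r_0$, it follows that, uniformly in $x$,

$$
\int_{B_r(x)}\rho^\varepsilon(t)+\int_0^t\!\!\int_{B_r(x)}\mathcal T\le\omega(r)+Cr^{-2}\sqrt t+o(1).\tag{5.4}
$$

We have $|\mathcal L\rho^\varepsilon|\le C\rho^\varepsilon(s^{-1}+v)$ and $(\rho^\varepsilon)^2\le\rho^\varepsilon/s$. Apply Lemma 2.1 on cylinders $Q_{\sqrt s/2}(s,x)$, and then Lemma 2.3. For $t\le r^2$, we get

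$$
\mathcal N_t(\rho^\varepsilon(t))\le C\big(\omega(r)+r^{-2}\sqrt t+o(1)\big)^{1/2}.\tag{5.5}
$$

The constant does not depend on $\ell$ or $R$. Take $r=R$, and choose first $\eta_0$ and then $\tau$ small. By continuity and (2.4), the assumption of this step persists on $[0,\tau]$ for small $\varepsilon$, and

$$
t\|\rho^\varepsilon\|_\infty+t^{1/2}\|E\|_\infty+t\|\nabla E\|_\infty\le\tfrac1{16}.\tag{5.6}
$$

Using (5.4) for small times and (5.6) for later times, we also obtain

$$
\lim_{r\to0}\ \limsup_{\varepsilon\to0}\ \sup_{t\le\tau,\ x}\ \int_{B_r(x)}\rho^\varepsilon(t)=0.\tag{5.7}
$$

From now on, constants may depend on $\ell$.

**Step 3.** We show that $w$ stays at distance of order $\sqrt t$ from the points $x_j$.

By (5.2) and (2.7),

$$
\begin{aligned}
\frac d{dt}\int\phi w={}&\int(\phi_t+\Delta\phi+E\cdot\nabla\phi+a\phi)w+\frac12\iint H_\phi\,ww\\
&+\int\phi\big(\mathcal T-\varepsilon(u+\rho^\varepsilon)w\big)+O\big(\|\nabla\phi\|_\infty\mathsf e(t)\big).
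\end{aligned}\tag{5.8}
$$

Let $\zeta_j$ be a cutoff supported in $B_{3\ell}(x_j)$ and equal to one on $\mathcal B_j=B_{2\ell}(x_j)$. Put

$$
\Psi=\sum_j\zeta_j\,(|x-x_j|-r_\varepsilon)_+^2+1-\sum_j\zeta_j,\qquad J(t)=\int\Psi w .
$$

The function $\Psi$ is nonnegative and bounded in $C^{1,1}$, so $\sqrt\Psi$ is uniformly Lipschitz. By the choice of $A$, we have $g_2\le C\varepsilon|\nabla G*w|^2$. By (2.2) and the Cauchy–Schwarz inequality,

$$
\Psi|\nabla G*w|^2\le C+2\big(|\nabla G|*(\sqrt\Psi w)\big)^2\le C+2\big(|\nabla G|*(\Psi w)\big)\big(|\nabla G|*w\big).
$$

The integral of the last product is at most $C\Lambda J$, by (2.3). Hence (5.6) and (3.2) give

$$
\int\Psi\mathcal T\le C\varepsilon+\Big(\frac1{16}+C\varepsilon\Lambda\Big)\frac Jt\le C\varepsilon+\frac J{8t}.
$$

Since $|\int E\cdot\nabla\Psi\,w|\le C(J/t)^{1/2}$, (5.8) yields $J'\le C+J/(4t)+C\mathsf e$. Moreover $J(0)=0$, so $J(t)=O(t)$ for each fixed $\varepsilon$. Integrate $(t^{-1/4}J)'$ and use (2.6) to get

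$$
J(t)\le Ct+C\varepsilon^{3/8}t^{1/4},\qquad\int_0^t\!\!\int\Psi\mathcal T\le Ct+o(1).\tag{5.9}
$$

**Step 4.** We show that the damping cannot reduce a spike below $8\pi$.

Put $m_j=\int\zeta_jw$ and $F=\mathbb T\setminus\bigcup_j\mathcal B_j$. We claim that, uniformly in $t\le\tau$,

$$
8\pi-m_j(t)\le o(1)+C\int_0^ts^{-1/2}\int_Fw(s)\,dx\,ds.\tag{5.10}
$$

Fix $\delta\in(0,1)$, and suppose $m_j(t)<8\pi-\delta$. Since $m_j(0)\to M_j\ge8\pi$, for small $\varepsilon$ there is a last time $t_*<t$ at which $m_j=8\pi-\delta$. By (5.7), there is $r_\delta\le\ell/2$ such that, for small $\varepsilon$, $\rho^\varepsilon$ has mass at most $\delta/2$ in every disc of radius $r_\delta$.

Consider such a disc centered in $\operatorname{supp}\zeta_j$, at a time in $[t_*,t]$. If it lies in $\mathcal B_j$, its $w$-mass is at most $8\pi-\delta$. Otherwise it has distance at least $\ell$ from all $x_i$, and its $w$-mass is at most $CJ\le1$, by (5.9) with $\tau$ small. Lemma 3.2 therefore gives

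$$
u(s,x)\le\min\Big\{e^\Lambda,\ \frac{C_\delta}{s-t_*}\Big\}\qquad(t_*<s\le t,\ x\in\operatorname{supp}\zeta_j).
$$

By (3.2), the mass removed by the damping is

$$
\varepsilon\int_{t_*}^t\!\!\int\zeta_j(u+\rho^\varepsilon)w\le C_\delta\,\varepsilon\Lambda=o(1).
$$

The derivatives of $\zeta_j$ vanish outside $F$, and $H_{\zeta_j}(x,y)=0$ unless $x\in F$ or $y\in F$. Integrating (5.8) over $[t_*,t]$ with $\phi=\zeta_j$ gives (5.10) with an additional $\delta$ on the right. Since $\delta$ is arbitrary, the claim follows.

**Step 5.** We show that $w$ converges to Dirac masses of weight $8\pi$.

Let $\xi_j=\xi_j^\varepsilon$ solve

$$
\dot\xi_j=E(t,\xi_j)+\sum_{i\ne j}m_i(t)\nabla G(\xi_j-\xi_i),\qquad\xi_j(0)=x_j.\tag{5.11}
$$

For small $\tau$, we have $|\dot\xi_j|\le Ct^{-1/2}$ and $\xi_j\in B_\ell(x_j)$. Put

$$
\Phi=\sum_j\zeta_j|x-\xi_j|^2+1-\sum_j\zeta_j,\qquad I(t)=\int\Phi w,\qquad\Theta(s)=s\log(e+1/s).
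$$

The function $\Theta$ is increasing and concave. We have $\int_Fw\le CI$, and $I\le Ct+o(1)$ by (5.9). We take $\phi=\Phi$ in (5.8) and estimate the terms as follows.

- In the first line of (5.8), the parts in which a variable lies in $F$ are bounded by $Ct^{-1/2}I$. Replacing $\int_{\mathcal B_j}w$ by $m_j$ below costs $CI$.
- On $\mathcal B_j$, we have $\Phi_t+\Delta\Phi+E\cdot\nabla\Phi=4+2(x-\xi_j)\cdot(E(x)-\dot\xi_j)$.
- On $\mathcal B_j\times\mathcal B_j$, (2.2) gives $\frac12H_\Phi\le-\frac1{2\pi}+C\Theta(|x-y|^2)$. By Jensen's inequality, the error contributes at most $C\Theta(I)$.
- The sets $\mathcal B_j\times\mathcal B_i$ with $i\ne j$ contribute
$$
\sum_j\sum_{i\ne j}\int_{\mathcal B_j}\!\int_{\mathcal B_i}2(x-\xi_j)\cdot\nabla G(x-y)\,w(y)w(x)\,dy\,dx .
$$
Replacing $\nabla G(x-y)$ by $\nabla G(\xi_j-\xi_i)$ costs $CI$. By (5.11), the resulting terms combine with those on $\mathcal B_j$ to leave $2(x-\xi_j)\cdot(E(x)-E(\xi_j))$, which contributes at most $2\|\nabla E\|_\infty I$.
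- Since $\int g_2\le C\varepsilon\int|\nabla v|^2\le C\varepsilon\int uv\le C\varepsilon\Lambda$, we have $\int\Phi\mathcal T\le\|\rho^\varepsilon\|_\infty I+C\varepsilon\Lambda/t$.

Note that $4m-m^2/2\pi\le4(8\pi-m)$ for all $m$. By (5.6), for small $\tau$,

$$
I'\le4\sum_j(8\pi-m_j)+\frac I{2t}+C\Theta(I)+C\Big(\mathsf e+\frac{\varepsilon\Lambda}t\Big).\tag{5.12}
$$

Let $\bar I(t)=\limsup_{\varepsilon\to0}I(t)$, so that $\bar I(t)\le Ct$. Insert (5.10) in (5.12) and integrate over $[s_0,t]$. Let $\varepsilon\to0$, using Fatou's lemma, and then let $s_0\to0$. We get

$$
\bar I(t)\le\int_0^t\Big(\frac{\bar I(s)}{2s}+C\Theta(\bar I(s))+C\int_0^sr^{-1/2}\bar I(r)\,dr\Big)ds .
$$

Put $Y(t)=\sup_{s\le t}\bar I(s)/s<\infty$. Since $\Theta(sY)\le s\Theta(Y)+sY\log(1/s)$, it follows for small $\tau$ that

$$
Y(t)\le\frac34Y(t)+C\int_0^t\Theta(Y(s))\,ds .
$$

Osgood's lemma gives $Y\equiv0$. Thus $I(t)\to0$ for every $t\le\tau$.

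Now (5.10) gives $m_j\ge8\pi-o(1)$ uniformly, and (5.12) gives $\limsup\int_s^t\sum_j(m_j-8\pi)\le0$ for $0<s<t$. So $m_j\to8\pi$ in $L^1_{\rm loc}(0,\tau]$. By (5.8), both $I'$ and $m_j'$ are bounded above by $C(t^{-1}+\mathsf e)$. Therefore

$$
I\to0\quad\text{and}\quad m_j\to8\pi\qquad\text{locally uniformly on }(0,\tau].\tag{5.13}
$$

**Step 6.** We pass to the limit.

By Lemma 2.3, along a subsequence $\rho^\varepsilon\to\rho$ locally uniformly on $(0,\tau]\times\mathbb T$, and $\xi_j^\varepsilon\to\xi_j$ uniformly. By (5.13), $w(t)\rightharpoonup8\pi\sum_j\delta_{\xi_j(t)}$. By (3.2), $\mathbf b\to\nabla G*\sigma$ in $L^1(\mathbb T)$ and $\mathcal T\rightharpoonup8\pi\sum_j\rho(t,\xi_j)\delta_{\xi_j}$, locally uniformly in $t>0$. Hence (5.2) and (5.11) give (1.4). By (5.5), $\mathcal N_t(\rho(t))\to0$ as $t\to0$.

To identify the initial value, note that

$$
\varepsilon\int_0^\tau\!\!\int(\rho^\varepsilon)^2\le\varepsilon M\int_0^\tau\min\{e^\Lambda,1/t\}\,dt=o(1).
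$$

By (5.4) near the points $x_j$, and by (5.9) away from them, for small fixed $r$,

$$
\int_0^t\!\!\int\mathcal T\le k\,\omega(r)+Cr^{-2}\sqrt t+o(1).
$$

In (5.3), let $\varepsilon\to0$, then $t\to0$, and then $r\to0$. This gives $\rho(t)\rightharpoonup\rho_0$. So the limit is a spike solution issued from $\sigma_0$. By Proposition 4.1, the whole family converges.

Away from the trajectories, $u^\varepsilon$ is locally bounded by Lemma 3.2. Interior Hölder estimates then give $u^\varepsilon\to\rho$ locally uniformly there. Finally, $u^2=(\rho^\varepsilon)^2+(u+\rho^\varepsilon)w$. By (5.8) with $\phi=\zeta_j$ and (5.13),

$$
\varepsilon\int_{t'}^{t''}\!\!\int\zeta_ju^2\longrightarrow8\pi\int_{t'}^{t''}\big(a+\rho(t,\xi_j)\big)\,dt\qquad(0<t'<t''\le\tau).
$$

Since $\varepsilon u^2\to0$ away from the trajectories, this proves (1.7). $\square$

### 5.2. Proofs of Theorems 1.1 and 1.2

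Fix $T$, and take $M>e^{a(T+1)}\sigma_0(\mathbb T)$. Let $u^\varepsilon$ have well-prepared data. By Corollary 3.1, the second condition in (1.6) holds uniformly at all times in $[0,T]$.

**Step 1.** We reach the first singular time.

By Propositions 4.1 and 5.1, there is a unique maximal spike solution issued from $\sigma_0$, defined on $(0,t_1)$. If $s$ ranges over a compact subset of this interval, the time $\tau$ associated with $\sigma(s)$ is bounded below. Repeated use of Proposition 5.1 on overlapping intervals proves Theorem 1.2 on $(0,t_1)$.

**Step 2.** We cross a singular time.

Let $t_1<T$. By (2.8), for $0\le\phi\in C^2$ the function $\int\phi\,d\sigma(t)-C\|\phi\|_{C^2}t$ is nonincreasing. So $\sigma(t_1-)$ exists.

Suppose that $\sigma(t_1-)(\{x\})<8\pi$. Then there are $r,\delta>0$ such that $\sigma(t)(\overline B_{2r}(x))\le8\pi-2\delta$ for $t_1-2r^2\le t<t_1$. Apply Lemma 3.2 to $u^\varepsilon$ and let $\varepsilon\to0$. It follows that $\sigma(t)$ has density at most $C_\delta r^{-2}$ on $B_r(x)$ for $t$ close to $t_1$. Hence $\sigma(t_1-)$ has no atom at $x$, and so it is admissible.

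If $s_\varepsilon\uparrow t_1$ slowly enough, the data $u^\varepsilon(s_\varepsilon)$ are well prepared for $\sigma(t_1-)$. Step 1 then gives the next maximal interval $(t_1,t_2)$ and the convergence on it. The shift $t_1-s_\varepsilon\to0$ has no effect, because the convergence is locally uniform and the limit is continuous. We continue by induction.

**Step 3.** We show that the singular times do not accumulate.

Let $0<t_n<T$. Choose $s_i\uparrow t_n$ such that $\rho(s_i)\rightharpoonup\rho_*$ and $\xi_j(s_i)\to y_j$. Then

$$
\sigma(t_n-)=\rho_*+8\pi\sum_j\delta_{y_j}.
$$

Let $\alpha_n$ be the total mass of the atoms of $\rho_*$. The new background is the atomless part of $\rho_*$, so $\int\rho$ drops by $\alpha_n$ at time $t_n$.

Suppose that $\alpha_n<\eta_0$. If the $y_j$ were distinct, Proposition 5.1 would apply to $\sigma(s_i)$ with $\ell$ and $R$ independent of large $i$. This would extend the solution beyond $t_n$, contrary to maximality. So two of the $y_j$ coincide. Since $\alpha_n<8\pi$, every atom of the admissible measure $\sigma(t_n-)$ is one of the $y_j$. Thus the number of spikes decreases.

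At every singular time, therefore, either $\alpha_n\ge\eta_0$ or spikes collide and their number decreases. In both cases $\sigma(t_n-)$ has an atom. Since $e^{-at}\int\rho$ is nonincreasing, the first case occurs only finitely often before time $T$. The second occurs at most $M/8\pi$ times in a row. Since $T$ is arbitrary, this proves Theorem 1.2 and parts (1) and (2) of Theorem 1.1.

**Step 4.** We prove continuous dependence.

Fix a metric for weak convergence. By Theorem 1.2, we can choose $\varepsilon_i\le1/i$ and solutions $u_i$ with $\varepsilon_i\log(e+\|u_i(0)\|_\infty)\le1/i$, such that $u_i(0)$ and $u_i(s_i)$ are within $1/i$ of $\sigma_0^i$ and $\sigma^i(s_i)$, respectively. These data are well prepared for $\sigma_0$. Hence $u_i(s_i)\rightharpoonup\sigma(t)$, and so $\sigma^i(s_i)\rightharpoonup\sigma(t)$. $\square$

## 6. Spike profiles and proofs of Theorems 1.3 and 1.4

We use the theorem of Chen and Li [6]: every positive solution of $-\Delta\log U=U$ on $\mathbb R^2$ with $\int U<\infty$ has the form $\lambda^2Q(\lambda(y-y_0))$. Note that $\int Q=8\pi$ and $\int Q^2=8\pi/3$.

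### 6.1. Proof of Theorem 1.3

**Step 1.** We bound the dissipation. Put

$$
\mathcal F=\int\Big(u\log u-\frac12uv\Big),\qquad\mathcal D=\int u\,|\nabla\log u-\nabla v|^2 .
$$

Then $|\mathcal F|\le C\Lambda$, and (1.3) gives

$$
\mathcal F'\le-\frac12\mathcal D+\frac12\int(1-S)^2u|\nabla v|^2+\int(au-\varepsilon u^2)(1+\log u-v).
$$

The last integral is at most $C\Lambda(1+\varepsilon\|u\|_2^2)$. By (2.1), (2.5) and (3.2),

$$
\int_{t'}^{t''}\mathcal D\,dt\le C\Lambda+C\varepsilon\Lambda^2\le C\Lambda .\tag{6.1}
$$

**Step 2.** We select good time intervals.

Write $h=h^\varepsilon$, and let $B$ be the disc in the statement. By Theorem 1.2, $h\to\infty$ and $y^\varepsilon-\xi_j\to0$ uniformly. At the maximum point, $|\nabla v|^2\le Ch$ by (2.2) and (2.3). So (2.9) gives $h'\le Ch^2$ almost everywhere. With $\Sigma=\int_{t'}^{t''}h\,dt$, the total variation of $\log h$ is therefore at most $C\Sigma+\Lambda$.

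Divide $[t',t'']$ into consecutive intervals $I_i$ with $\int_{I_i}h=1$, apart from a last incomplete one. Fix $K\ge1$. Call $I_i$ *good* if it is neither first nor last and, on $I_{i-1}\cup I_i$, the variation of $\log h$ is at most $K$ and $\int\mathcal D\,dt\le(\varepsilon\Lambda)^{1/2}$. Let $Z$ be the union of the other intervals. By (6.1) and (3.2),

$$
\varepsilon\int_Zh\,dt\le\frac CK\,\varepsilon\Sigma+o(1).\tag{6.2}
$$

**Step 3.** We identify the profile at good times.

Take any $\varepsilon_n\to0$ and times $s_n\notin Z$. Rescale about $(s_n,y^{\varepsilon_n}(s_n))$ with $\lambda_n=h(s_n)^{-1/2}$. Lemma 3.1 applies with $A=e^K$ and $T_*=e^{-K}$.

The integral $\int\mathcal D\,dt$ is scale invariant and tends to zero on these intervals. So the limit satisfies $\nabla U=U\,\mathsf K*U$, and by continuity this also holds at time $0$. At that time, $U$ has finite mass and attains its maximum value $1$ at the origin. Since $\mathsf K*U$ is bounded, $U$ is positive, and $-\Delta\log U=U$. Thus $U(0,\cdot)=Q$. This proves convergence to $Q$, uniformly for $t\notin Z$.

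The profile $Q$ carries the entire weight $8\pi$ of the atom. Hence the mass of $u$ in $B_r(\xi_j)\setminus B_{R/\sqrt h}(y^\varepsilon)$ is arbitrarily small when $r$ is small, $R$ is large, and $\varepsilon\to0$. On this set $u^2/h\le u$, while on $B\setminus B_r(\xi_j)$ the function $u$ is bounded. Therefore

$$
\frac1h\int_Bu^2\longrightarrow\int Q^2=\frac{8\pi}3\qquad\text{uniformly for }t\notin Z .
$$

At all times, $\int_Bu^2\le Mh$. By (6.2),

$$
\Big|\varepsilon\int_{t'}^{t''}\!\!\int_Bu^2-\frac{8\pi}3\,\varepsilon\Sigma\Big|\le\Big(\frac CK+o(1)\Big)\varepsilon\Sigma+o(1).
$$

For large $K$, this and (2.1) show that $\varepsilon\Sigma$ is bounded. Letting $K\to\infty$ and using (1.7) gives (1.8). Finally, choosing $K=K(\varepsilon)\to\infty$ slowly gives the sets $Z^\varepsilon$. $\square$

### 6.2. Proof of Theorem 1.4

Use the variables (1.2). The masses of $u_n$ are bounded, and $\varepsilon_n\|u_n\|_2^2=a\int u_n$. By (2.5), $\varepsilon_n\|v_n\|_\infty\to0$, so $S\ge\frac12$ for large $n$. Proposition 3.1 with $t_*=1$ gives $\varepsilon_n\log(e+\|u_n\|_\infty)\to0$.

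Pass to a subsequence with $u_n\rightharpoonup\sigma_0$. By Lemma 3.2, $u_n$ is uniformly bounded near every point $x$ with $\sigma_0(\{x\})<8\pi$. So $\sigma_0$ is admissible. If it had no atoms, $u_n$ would be uniformly bounded on $\mathbb T$. Then $a\int u_n\le C\varepsilon_n\int u_n$, which is impossible. Hence $k\ge1$.

The data $u_n$ are well prepared for $\sigma_0$. By Theorem 1.2, $\sigma(t)=\sigma_0$ on $(0,t_1)$. Thus every atom has weight $8\pi$, and $\sigma_0$ is a stationary solution of (1.4).

The local maxima $h_n$ do not depend on time, so (1.8) gives $\varepsilon_nh_n\to3(a+\rho(x_j))>0$. In particular, $Z^{\varepsilon_n}\ne[t',t'']$ for large $n$, and the rescaled profiles converge to $Q$. Since $\mathsf u_n=\varepsilon_nu_n/b$ and $h_n/(\nu\chi_n)\to H_j$, the theorem follows. $\square$

## References

1. J. Bedrossian and N. Masmoudi, *Existence, uniqueness and Lipschitz dependence for Patlak–Keller–Segel and Navier–Stokes in $\mathbb R^2$ with measure-valued initial data*, Arch. Ration. Mech. Anal. **214** (2014).
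2. I. Gallagher and T. Gallay, *Uniqueness for the two-dimensional Navier–Stokes equation with a measure as initial vorticity*, Math. Ann. **332** (2005).
3. L. Chen, I. Ruau and W. Shen, *Chemotaxis models with signal-dependent sensitivity and a logistic-type source, I: Boundedness and global existence*, J. Differential Equations **476** (2026), 114477.
4. L. Chen, I. Ruau and W. Shen, *Chemotaxis models with signal-dependent sensitivity and a logistic-type source, II: Persistence and stabilization*, arXiv:2604.02599.
5. L. Chen, I. Ruau and W. Shen, *Chemotaxis models with signal-dependent sensitivity and a logistic-type source, III: Bifurcation and spike-like solutions*, arXiv:2610.20976.
6. W. Chen and C. Li, *Classification of solutions of some nonlinear elliptic equations*, Duke Math. J. **63** (1991).
7. C. Collot, T.-E. Ghoul, N. Masmoudi and V. T. Nguyen, *Singularity formed by the collision of two collapsing solitons in interaction for the 2D Keller–Segel system*, arXiv:2409.05363.
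8. J. Dolbeault and C. Schmeiser, *The two-dimensional Keller–Segel model after blow-up*, Discrete Contin. Dyn. Syst. **25** (2009).
9. N. Fournier and Y. Tardy, *A simple proof of non-explosion for measure solutions of the Keller–Segel equation*, arXiv:2202.03508.
10. W. Jäger and S. Luckhaus, *On explosions of solutions to a system of partial differential equations modelling chemotaxis*, Trans. Amer. Math. Soc. **329** (1992).
11. L. Jin, Q. Wang and Z. Zhang, *Pattern formation in Keller–Segel chemotaxis models with logistic growth*, Internat. J. Bifur. Chaos **26** (2016), 1650033.
12. F. Kong, M. J. Ward and J. Wei, *Existence, stability and slow dynamics of spikes in a 1D minimal Keller–Segel model with logistic growth*, J. Nonlinear Sci. **34** (2024), 51.
13. F. Kong, J. Wei and L. Xu, *Existence of multi-spikes in the Keller–Segel model with logistic growth*, Math. Models Methods Appl. Sci. **33** (2023).
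14. O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, *Linear and Quasilinear Equations of Parabolic Type*, Amer. Math. Soc., 1968.
15. J. Lankeit, *Chemotaxis can prevent thresholds on population density*, Discrete Contin. Dyn. Syst. Ser. B **20** (2015).
16. S. Luckhaus, Y. Sugiyama and J. J. L. Velázquez, *Measure valued solutions of the 2D Keller–Segel system*, Arch. Ration. Mech. Anal. **206** (2012).
17. J. Moser, *A Harnack inequality for parabolic differential equations*, Comm. Pure Appl. Math. **17** (1964).
18. T. Nagai, *Blowup of nonradial solutions to parabolic-elliptic systems modeling chemotaxis in two-dimensional domains*, J. Inequal. Appl. **6** (2001), 37–55.
19. A. I. Nazarov and N. N. Ural'tseva, *The Harnack inequality and related properties for solutions of elliptic and parabolic equations with divergence-free lower-order coefficients*, St. Petersburg Math. J. **23** (2012).
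20. K. J. Painter and T. Hillen, *Spatio-temporal chaos in a chemotaxis model*, Phys. D **240** (2011), 363–375.
21. T. Senba and T. Suzuki, *Chemotactic collapse in a parabolic-elliptic system of mathematical biology*, Adv. Differential Equations **6** (2001).
22. T. Suzuki, *Free Energy and Self-Interacting Particles*, Birkhäuser, 2005.
23. J. J. L. Velázquez, *Point dynamics in a singular limit of the Keller–Segel model, 1 and 2*, SIAM J. Appl. Math. **64** (2004).
24. J. J. L. Velázquez, *Well-posedness of a model of point dynamics for a limit of the Keller–Segel system*, J. Differential Equations **206** (2004).
25. D. Wei, *Global well-posedness and blow-up for the 2-D Patlak–Keller–Segel equation*, J. Funct. Anal. **274** (2018).
26. M. Winkler, *How far can chemotactic cross-diffusion enforce exceeding carrying capacities?*, J. Nonlinear Sci. **24** (2014).
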